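\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in,letterpaper]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathscr F}
\newcommand{\cm}{\mathscr C}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\loc}{\mathrm{loc}}
\allowdisplaybreaks

\title[Gravitating monopoles and extremal black holes]{Global bifurcation of gravitating monopoles to extremal black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The 't Hooft--Polyakov monopole coupled to Einstein gravity depends on two parameters: the gravitational coupling $\alpha$, and the ratio $\beta$ of the Higgs mass to the vector boson mass. Computations going back to 1992 indicate that the family of regular monopoles ends in an extremal black hole. We prove this. For every $\beta\ge0$ we continue the flat monopole to a global curve of horizonless solutions, along which the curvature stays bounded and a degenerate horizon forms.

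We also identify the limit. For $\beta\le 2$ the exterior of the horizon is exactly extremal Reissner--Nordstr\"om, as predicted by Lee--Nair--Weinberg and Breitenlohner--Forg\'acs--Maison. For large $\beta$ it is an extremal black hole with non-Abelian hair, as predicted by Lue--Weinberg.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec intro}

Smooth magnetic monopoles were found by 't Hooft \cite{tH} and Polyakov \cite{Pol} in 1974, in the $SU(2)$ Yang--Mills theory with a Higgs field in the adjoint representation. Prasad and Sommerfield \cite{PS} gave a closed formula when the Higgs field is massless, and Tyupkin, Fateev and Shvarts \cite{TFS} proved existence in general. The mass of a monopole grows with the vacuum value $v$ of the Higgs field while its size shrinks. Once gravity is included \cite{NWP}, one therefore expects it to become a black hole when $v$ is comparable to the Planck mass.

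In this paper we study that transition for static, spherically symmetric solutions of the Einstein--Yang--Mills--Higgs equations. The metric is
\[
g=-A^2\mu\,dt^2+\mu^{-1}dr^2+r^2d\Omega^2,
\]
and the gauge and Higgs fields are described by amplitudes $w(r)$ and $h(r)$. We measure lengths in units of the inverse vector boson mass $m_W^{-1}$ and put
\[
\eps=\alpha^2=4\pi G_{\rm Newton}v^2,\qquad \beta=m_H/m_W,\qquad \lambda=\beta^2/2 .
\]
The field equations \cite{LNW,BFM1} are then
\begin{equation}\label{EYMH}
\left\{\begin{aligned}
(A\mu w')'&=r^{-2}AwF, &\qquad (r\mu)'&=1-2\eps(\mu k+P),\\
(r^2A\mu h')'&=AhG, & rA'&=2\eps kA,
\end{aligned}\right.
\end{equation}
where
\begin{gather*}
F:=w^2-1+r^2h^2,\qquad G:=2w^2+\lambda r^2(h^2-1),\qquad k:=(w')^2+\tfrac12r^2(h')^2,\\
P:=P_1+P_2+P_3:=\frac{(1-w^2)^2}{2r^2}+w^2h^2+\frac\lambda4r^2(1-h^2)^2 .
\end{gather*}
By a \emph{monopole} we mean a solution on $(0,\infty)$ with $\mu,A>0$ that has a regular center,
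\begin{equation}\label{center}
(w,h,\mu)\to(1,0,1),\quad h'\to a,\quad w'/r\to-2b\qquad\text{as }r\to0
\end{equation}
for some $a,b\in\R$, and satisfies $(w,h,\mu)\to(0,1,1)$ as $r\to\infty$. Its mass is $M=\lim_{r\to\infty}r(1-\mu)/2$. A horizon is a zero of $\mu$, and there the equations for $w$ and $h$ lose ellipticity. The basic example is the extremal Reissner--Nordstr\"om black hole
\begin{equation}\label{ERN}
w=0,\qquad h=1,\qquad A=1,\qquad \mu=(1-\alpha/r)^2,\qquad M=\alpha .
\end{equation}

In 1992 Lee--Nair--Weinberg \cite{LNW}, Ortiz \cite{Ortiz} and Breitenlohner--Forg\'acs--Maison \cite{BFM1} followed the monopole numerically from $\alpha=0$. In the picture that emerged, the branch stays in a bounded range of $\alpha$, the minimum of $\mu$ drops to zero, and the exterior of the resulting horizon is \eqref{ERN}. The formal analysis in \cite{LNW} allows a second kind of horizon, lying in the core of the monopole. Its authors could not exclude this possibility, though they considered it especially doubtful for $\beta<2$. Lue and Weinberg \cite{LW} later found numerically that it does occur for $\beta$ larger than about $12$, and that the limit then carries non-Abelian hair. This picture remains the benchmark for numerical work on related models; see for instance \cite{DF}.

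The rigorous results that we know of do not reach the transition. Oliynyk \cite{Oli} constructed monopoles with $\beta=0$ and small $\alpha$ by a perturbation argument. Breitenlohner, Forg\'acs and Maison \cite{BFM2} proved existence theorems for the model $\beta=\infty$, in which $h$ is frozen and the center is a conical singularity. For finite $\beta$, the papers \cite{LNW,BFM2,LW} contain a local analysis of degenerate horizons, which does not show that any family of monopoles approaches one. An extremal limit is known in the pure Einstein--Yang--Mills theory \cite{BFM0,SW}, but there it is produced by letting the number of zeros of $w$ tend to infinity.

Our goal is to prove that the transition takes place and to determine its outcome. We establish the following.
\begin{enumerate}[label=\rm(\roman*)]
\item For every $\beta\ge0$ the flat monopole continues to a curve of monopoles along which $\min\mu\to0$, while $\alpha$, the mass and the curvature stay bounded; see Theorem \ref{thm global}.
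\item At the end of the curve, along subsequences, the solutions split into a regular interior with an infinite throat and an exterior with a degenerate horizon. For $\beta\le2$ the exterior is always \eqref{ERN}. For large $\beta$ it always has hair, and the critical coupling tends to $1/\sqrt2$ as $\beta\to\infty$; see Theorem \ref{thm limit}.
\end{enumerate}

The strategy comes from the work of Chen and Jin \cite{CJ} on solitary waves of non-Hamiltonian Boussinesq systems. They continue a known solution using the analytic global bifurcation theory of Chen, Walsh and Wheeler \cite{CWW}, which builds on \cite{Dancer,BT}, and they use a cooperative structure to keep both components monotone. Monotone fronts are then excluded by an identity which is not a conservation law, but whose defect has a sign on monotone solutions. For their slow waves this leaves loss of ellipticity as the only way for the curve to end.

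For a given metric, the equations for $(-w,h)$ in \eqref{EYMH} are cooperative, and this is enough to preserve monotonicity. The first new difficulty is to obtain estimates that do not deteriorate as $\min\mu\to0$. We derive them in Section \ref{subsec apriori} from Riccati inequalities for the logarithmic derivatives of $w$ and $h$. The second is to identify what remains after ellipticity is lost. In terms of proper distance the limiting exterior is a monotone front, joining a cylinder to the vacuum. The signed identity \eqref{defect} shows that for $\beta\le2$ no such front can start in the core, which removes the case left open in \cite{LNW} in this range.

\section{Bifurcation from the flat monopole}\label{sec bif}

Throughout, $\beta\ge0$ is fixed. We write $D=r\partial_r$ and $u=1-w$. Eliminating $A$ from \eqref{EYMH} gives
\begin{equation}\label{reduced}
\left\{\begin{aligned}
\mu D^2w+(1-2\mu-2\eps P)Dw-wF&=0,\\
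\mu D^2h+(1-2\eps P)Dh-hG&=0,\\
D\mu+\mu-1+2\eps(\mu k+P)&=0,
\end{aligned}\right.
\end{equation}
and $A$ is recovered from a solution of \eqref{reduced} up to a constant factor. We call a monopole \emph{monotone} if
\begin{equation}\label{nodal}
0<w<1,\qquad 0<h<1,\qquad w'<0,\qquad h'>0\qquad\text{on }(0,\infty).
\end{equation}

\subsection{Flat solutions}\label{subsec flat}
We need two preliminary facts, whose proofs are given in Appendix \ref{appendix}. The first says that weak decay at $r=0$ implies regularity.

\begin{lem}\label{lem center}
Let $(w,h,\mu)$ solve \eqref{reduced} on $(0,\rho]$ with $\mu\ge c>0$, and suppose that for some $\delta\in(0,1)$
\[
|1-\mu|+|h|+|Dh|+r^{-1}(|u|+|Du|)\le C_0r^\delta .
\]
Then \eqref{center} holds, with $a\ne0$ unless $h\equiv0$, and
\begin{equation}\label{near zero}
|D^ju|\le Cr^2,\quad |D^jh|\le Cr\quad(j\le2),\qquad |1-\mu|+|D\mu|\le Cr^2 .
\end{equation}
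The constant $C$ depends only on $\rho,c,\delta,C_0,\beta$ and a bound for $|\eps|$.
\end{lem}

In particular $a\neq0$ for every monopole. The second fact concerns $\alpha=0$, where $\mu\equiv1$. Existence is classical \cite{TFS}, and for $\beta=0$ uniqueness is due to Maison \cite{Maison}.

\begin{proposition}[The flat monopole]\label{prop flat}
For $\alpha=0$ there is exactly one monopole with $0<w<1$ and $0<h<1$. It is monotone.
\end{proposition}

\subsection{A priori estimates}\label{subsec apriori}
We use the variables of \cite{BFM0,BFM2}. Let
\[
N:=\sqrt\mu,\qquad d\tau:=\frac{dr}{rN},\qquad e^\nu:=AN,\qquad \kappa:=\dot\nu+N,\qquad \gamma:=\kappa-2N,
\]
where the dot is $d/d\tau$. Proper radial distance is $\int r\,d\tau$. With $K:=\mu k=\dot w^2/r^2+\dot h^2/2$, system \eqref{EYMH} becomes (compare \cite[(9)--(10)]{BFM2})
\begin{equation}\label{tau system}
\left\{\begin{aligned}
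&\dot r=rN,\qquad \ddot w+\gamma\dot w=wF,\qquad \ddot h+\kappa\dot h=hG,\\
&\dot N=(\kappa-N)N-2\eps K,\qquad \dot\kappa=1-\kappa^2+2\eps\big(\dot w^2/r^2-P_2-2P_3\big),
\end{aligned}\right.
\end{equation}
together with the constraint
\begin{equation}\label{constraint}
2\kappa N=1+N^2+2\eps(K-P).
\end{equation}
Combining these equations we also have
\begin{equation}\label{Komar}
\dot N=\tfrac12(1-N^2)-\eps(K+P),\qquad \ddot\nu+\kappa\dot\nu=2\eps\big(\dot w^2/r^2+P_1-P_3\big).
\end{equation}

Consider any monopole with $\eps\ge0$. Since $r(1-\mu)=2\eps\int_0^r(\mu k+P)$, we have $0<N\le1$, so $\tau$ ranges over all of $\R$. As in \cite{BFM0}, we look at $\sigma:=\kappa+N$. By \eqref{tau system},
\begin{equation}\label{sigma}
\dot\sigma\le1-(\kappa^2-\kappa N+N^2)\le1-\max\{\sigma^2/4,\ \gamma_+^2\},
\end{equation}
where $\gamma_+=\max\{\gamma,0\}$. If $|\sigma|>2$ somewhere, then $\sigma$ blows up in finite forward or backward time. Hence
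\begin{equation}\label{geometry}
|\sigma|\le2,\qquad -3\le\kappa\le2,\qquad -5\le\gamma\le2,\qquad \dot N\le2N,\qquad 4N\ge1-2\eps P,
\end{equation}
the last inequality coming from \eqref{constraint}. Where they are defined, $y:=\dot h/h$ and $z:=-\dot w/w$ satisfy
\begin{equation}\label{Riccati}
\dot y=-y^2-\kappa y+G,\qquad \dot z=z^2-\gamma z-F .
\end{equation}
We will also use the identities
\begin{equation}\label{squares}
(A\mu ww')'=A\mu(w')^2+r^{-2}Aw^2F,\qquad (r^2A\mu hh')'=r^2A\mu(h')^2+Ah^2G .
\end{equation}
Both $w$ and $h$ are nontrivial solutions of linear homogeneous equations, so neither has a double zero. Since $w\to0$ at infinity, the first identity shows that
\begin{equation}\label{tail sign}
F>0\text{ on }[r_0,\infty)\quad\Longrightarrow\quad ww'<0\text{ on }[r_0,\infty).
\end{equation}

The first estimate does not require monotonicity.

\begin{proposition}[Maximal coupling]\label{prop max}
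There is $\bar\alpha(\beta)<\infty$ such that no monopole exists for $\alpha>\bar\alpha(\beta)$.
\end{proposition}
\begin{proof}
Suppose that $\alpha\ge20$ and choose $\tau_0$ with $h(\tau_0)=\frac12$. By \eqref{Komar}, $\eps\int_{\tau_0}^{\tau_0+1}(K+P)\,d\tau\le\frac32$. Thus $|h-\frac12|\le\sqrt3/\alpha<\frac1{10}$ on this interval, and it contains a point $\tau_1$ where $K+P\le3/(2\eps)$. If $\beta>0$ we are done, because at $\tau_1$
\[
P\ge w^2h^2+\tfrac\beta2|1-w^2|(1-h^2)\ge\tfrac4{25}\min\{1,2\beta\}.
\]

Let $\beta=0$. By \eqref{squares}, $h$ is nondecreasing with values in $[0,1]$. By \eqref{Komar}, $re^\nu\dot\nu$ is nondecreasing. It vanishes at the center, so $\kappa\ge N>0$ and $\gamma\ge-1$. At $\tau_1$ we have $w^2\le10/\eps$ and $r^2\ge\eps(1-w^2)^2/3\ge125$. Therefore $F\ge19$ for $\tau\ge\tau_1$, and $z>0$ there by \eqref{tail sign}. In fact $z>1$, since $\dot z\le-17$ whenever $0<z\le1$. It follows that $\int_{\tau_1}^\infty w^2\,d\tau\le5/\eps$.

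Now $\dot\kappa\ge1-2\kappa-2\eps w^2$ gives $2\int_s^t\kappa\,d\tau\ge t-s-12$ for $\tau_1\le s\le t$. Solving $\ddot h+\kappa\dot h=2hw^2$ for $\dot h$ and integrating, we find
\[
\frac25\le\int_{\tau_1}^\infty\dot h\,d\tau\le2e^6\Big(\dot h(\tau_1)+2\int_{\tau_1}^\infty w^2\,d\tau\Big)\le2e^6\Big(\frac{\sqrt3}\alpha+\frac{10}{\alpha^2}\Big),
\]
which bounds $\alpha$.
\end{proof}

The constants in the next lemma do not depend on a lower bound for $\mu$.

\begin{lem}[Pointwise bounds]\label{lem pointwise}
Let $\theta=1/20$. There is an absolute constant $C$ such that every monotone monopole with $\eps\ge0$ satisfies
\begin{equation}\label{universal}
|\dot w|+|\dot h|\le C,\qquad \lambda r^2(1-h^2)\le C,\qquad r^2h^2w\le C,\qquad u\le Cr^{1+\theta}.
\end{equation}
Moreover, with a constant $C_\beta$ depending only on $\beta$,
\begin{equation}\label{P bound}
h\le C_\beta r^{1/2},\qquad P\le C_\beta\min\{r^{2\theta},r^{-2}\}.
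\end{equation}
\end{lem}
\begin{proof}
We have $y>0$, $y\to1$ as $\tau\to-\infty$, and $\dot y\le-y^2+3y+2$. Hence $\dot h\le y\le4$. Integrating the equation for $y$ shows that $\int_{\tau-1}^\tau\lambda r^2(1-h^2)\le C$. On this interval $r\ge r(\tau)/e$ and $h\le h(\tau)$, which gives the second bound in \eqref{universal}.

The function $p=-\dot w>0$ has integral $1$ over $\R$ and satisfies $\dot p\le5p+1$. So $p\le C$ by Gronwall's inequality. Integrating the equation for $w$ now yields $\int_{\tau-1}^\tau r^2h^2w\le C$. On this interval $w\ge w(\tau)$ and $h\ge e^{-4}h(\tau)$, and the third bound follows.

Next let $r_1$ be the radius at which $w=\frac23$. We claim that $r_1$ is bounded below by an absolute constant. Suppose that $r_1<\frac16$. For $r_1\le r\le\frac16$ we have $-F\ge\frac{19}{36}$. Since $z>0$, \eqref{sigma} gives $\gamma z\le\frac12z^2+\frac12(1-\dot\sigma)$. Therefore $\xi:=z-\sigma/2$ satisfies
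\[
\dot\xi\ge\tfrac12z^2+\tfrac1{36}\ge\tfrac12(|\xi|-1)_+^2+\tfrac1{36}.
\]
The reciprocal of the right side is integrable over $\xi\in\R$, so the $\tau$-length of this region is at most an absolute constant. That length is at least $\log(1/(6r_1))$, and the claim follows.

Put $\varphi=r^{1+\theta}$. From \eqref{constraint} and \eqref{Komar} we get $\dot N+\kappa N=1-2\eps P$, and so
\[
\ddot\varphi+\gamma\dot\varphi=(1+\theta)\big(1-2\eps P-(1-\theta)N^2\big)\varphi\le(1+\theta)\varphi .
\]
On the other hand, for $r\le r_1$,
\[
\ddot u+\gamma\dot u=w(1+w)u-r^2h^2w\ge\tfrac{10}9u-r^2 .
\]
At a local maximum of $u/\varphi$ in $(0,r_1)$ these inequalities force $u\le20r^2$, and hence $u\le u^{(1+\theta)/2}\le20\varphi$. Also $u/\varphi\to0$ as $r\to0$, and $u/\varphi\le r_1^{-1-\theta}$ for $r\ge r_1$. This completes the proof of \eqref{universal}.

Consequently $G\ge\frac32$ on an interval $(0,r_\beta]$ depending only on $\beta$. There $\dot y>0$ whenever $y=\frac12$, so $Dh/h\ge y\ge\frac12$ and $h\le(r/r_\beta)^{1/2}$. The bound for $P$ follows term by term.
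\end{proof}

\begin{lem}[Uniform asymptotics]\label{lem ends}
There are $R>1$ and $C$, depending only on $\beta$, with the following property. For every monotone monopole with $\eps\ge0$, we have $N\ge\frac18$ outside $(1/R,R)$, the bounds \eqref{near zero} hold for $r\le1/R$, and for $r\ge R$ and $j\le2$,
\begin{equation}\label{near infinity}
|D^jw|\le Cr^{j-2},\qquad |D^j(1-h)|\le\frac Cr(1+\beta r)^{j-1},\qquad |1-\mu|+|D\mu|\le\frac Cr .
\end{equation}
Moreover $M\le C$, we may normalize $A(\infty)=1$, and then
\begin{equation}\label{mass tail}
|M-\tfrac12r(1-\mu)|+|\log A|\le C/r\qquad\text{for }r\ge R .
\end{equation}
\end{lem}
\begin{proof}
The lower bound for $N$ follows from \eqref{geometry}, \eqref{P bound} and Proposition \ref{prop max}. For $r\le1/R$, regard the first two equations of \eqref{reduced} as linear equations for $u$ and $h$ with bounded coefficients in the variable $\log r$. Lemma \ref{lem pointwise} then gives $|Du|\le Cr^{1+\theta}$ and $|Dh|\le Cr^{1/2}$. Thus $k+P\le Cr^{2\theta}$ and $1-\mu\le Cr^{2\theta}$, and Lemma \ref{lem center} applies.

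Let $r\ge R$. If $\beta>0$, then $1-h\le Cr^{-2}$ by \eqref{universal}. If $\beta=0$, then since $A$ is nondecreasing,
\begin{equation}\label{flux}
r^2\mu h'\le2\int_0^rhw^2 .
\end{equation}
Here $hw^2\le h\sqrt w\le\min\{1,C/r\}$, so $1-h\le C(1+\log r)/r$. In both cases, after enlarging $R$, we have $h\ge\frac12$ and therefore $w\le Cr^{-2}$. For $\beta=0$, \eqref{flux} now improves to $h'\le Cr^{-2}$. The remaining derivative bounds for $w$ and $h$ follow from \eqref{reduced}, using linear estimates on intervals of length one. Hence $k+P\le Cr^{-2}$. Integrating the equations for $\mu$ and $A$, and using $r(1-\mu)\le R$ at $r=R$, we obtain the other assertions.
\end{proof}

\subsection{Local theory}\label{subsec local}
Fix smooth functions $(w_*,h_*)$ equal to $(1,0)$ for $r\le1$ and to $(0,1)$ for $r\ge2$. Introduce the weights
\[
\omega:=\Big(\frac r{1+r^2}\Big)^{1/2},\qquad \omega_1:=\frac{r\omega}{1+r},\qquad \omega_2:=\frac{\omega}{1+\beta r},\qquad\omega_3:=\omega .
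\]
Let $\X$ be the Banach space of triples $f\in C^2\times C^2\times C^1$ on $(0,\infty)$ with finite norm
\[
\|f\|_\X:=\sum_{j\le2}\sup\frac{|D^jf_1|}{(1+r)^j\omega_1}+\sum_{j\le2}\sup\frac{|D^jf_2|}{(1+\beta r)^j\omega_2}+\sum_{j\le1}\sup\frac{|D^jf_3|}{\omega_3},
\]
and let $\Y$ be the space of continuous triples with finite norm $\sum_i\sup|f_i|/\omega_i$. Our unknown is $U=(w-w_*,h-h_*,\mu-1)\in\X$. Define $\F(U,\eps)$ to be the left side of \eqref{reduced}, with the first row divided by $(1+r)^2$ and the second by $(1+\beta r)^2$. For $U\in\X$ we have $k+P=O(\omega^2)$. It follows that $\F\colon\X\times\R\to\Y$ is a continuous polynomial map, and in particular real analytic. Set
\[
\mathcal O:=\{U\in\X:\ \inf\mu>0\}.
\]
By Lemma \ref{lem center}, zeros of $\F$ with $U\in\mathcal O$ are monopoles. By Lemma \ref{lem ends}, monotone monopoles belong to $\mathcal O$. We denote the flat monopole by $U_0$.

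\begin{lem}\label{lem index}
For $U\in\mathcal O$ and $\eps\in\R$, the operator $\F_U(U,\eps)\colon\X\to\Y$ is Fredholm of index $0$.
\end{lem}
\begin{proof}
After its first two rows are divided by $\mu$, the operator has the form $\operatorname{diag}(L_1,L_2,D+1)+T$, where
\[
L_1=\frac{D^2-D-2-r^2}{(1+r)^2},\qquad L_2=\frac{D^2+D-2(1+r)^{-1}-\beta^2r^2}{(1+\beta r)^2}.
\]
The remainder $T$ contains none of $D^2f_1$, $D^2f_2$, $Df_3$, and satisfies $|(Tf)_i|\le C\omega\,\omega_i\|f\|_\X$. Since $\omega$ vanishes at both ends, $T$ is compact by the Arzel\`a--Ascoli theorem. The operator $D+1$ has the bounded inverse $f\mapsto r^{-1}\int_0^rf$.

In the variables $\log r+r$ and $\log r+\beta r$ respectively, $L_1$ and $L_2$ have asymptotically constant coefficients. At $r=0$ their characteristic roots are $2,-1$ and $1,-2$, while the weights have exponents $\frac32$ and $\frac12$. At infinity the roots are $\pm1$ and the weights have exponent $0$, except for $L_2$ with $\beta=0$, where the roots are $0,-1$ and the exponent is $-\frac12$. In each case the exponent lies strictly between the roots. Hence $L_1$ and $L_2$ are Fredholm of index $0$; see \cite{Palmer}.
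\end{proof}

\begin{lem}\label{lem kernel}
The operator $\F_U(U_0,0)$ is injective.
\end{lem}
\begin{proof}
Let $(-\phi,\psi,m)$ be in the kernel. Then $(D+1)m=0$, so $m=0$, and
\begin{equation}\label{linearized}
-\phi''+V_1\phi=2wh\psi,\qquad -(r^2\psi')'+V_2\psi=4wh\phi,
\end{equation}
with $V_1=(3w^2-1)/r^2+h^2$ and $V_2=2w^2+\lambda r^2(3h^2-1)$. The rescaled functions $W=w(tr)$ and $H=th(tr)$ satisfy
\begin{equation}\label{scaled}
W''=W\Big(\frac{W^2-1}{r^2}+H^2\Big),\qquad (r^2H')'=H\big(2W^2+\lambda r^2(H^2-t^2)\big).
\end{equation}
Differentiating at $t=1$, we see that the positive functions $\phi_0=-rw'$ and $\psi_0=h+rh'$ solve \eqref{linearized} with $2\lambda r^2h$ added to the right side of the second equation. For compactly supported $f,g$ this gives the Picone identity
\begin{align*}
Q(f,g)&:=\int\big[2(f')^2+2V_1f^2+r^2(g')^2+V_2g^2-8whfg\big]\,dr\\
&=\int\Big[2\phi_0^2\Big|\Big(\frac f{\phi_0}\Big)'\Big|^2+r^2\psi_0^2\Big|\Big(\frac g{\psi_0}\Big)'\Big|^2+4wh\phi_0\psi_0\Big(\frac f{\phi_0}-\frac g{\psi_0}\Big)^2+\frac{2\lambda r^2hg^2}{\psi_0}\Big]\,dr .
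\end{align*}
For a cutoff function $\chi$, \eqref{linearized} yields $Q(\chi\phi,\chi\psi)=\int(\chi')^2(2\phi^2+r^2\psi^2)\,dr$. Note that $\psi=O(1/r)$ at infinity. For $\beta>0$ this follows from the definition of $\X$, and for $\beta=0$ from the integrability of $(r^2\psi')'$.

Take $\chi=1$ on $[1/n,n]$, supported in $[1/(2n),2n]$, with $|\chi'|\le C/r$. Then $Q(\chi\phi,\chi\psi)\to0$ as $n\to\infty$. Hence $\phi/\phi_0$ and $\psi/\psi_0$ equal the same constant. It is zero, because $\psi\to0$ and $\psi_0\ge h\to1$ at infinity.
\end{proof}

The implicit function theorem now gives the following.

\begin{theorem}[Weakly gravitating monopoles]\label{thm local}
There are $\eps_0>0$ and a real-analytic curve of solutions
\[
\cm_\loc=\{(U(\eps),\eps):\ 0<\eps<\eps_0\}\subset\mathcal O\times\R
\]
along which $\F_U$ is invertible, with $U(\eps)\to U_0$ as $\eps\to0$. Every zero of $\F$ with $\eps>0$ that is sufficiently close to $(U_0,0)$ lies on $\cm_\loc$.
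\end{theorem}

\subsection{Nodal pattern}\label{subsec nodal}
We use the cooperative structure in the following form: while one field is monotone, the other cannot recover from a wrong turn.

\begin{lem}\label{lem turn}
Consider a solution of \eqref{EYMH} with $w,h,\mu,A>0$ on $J=[r_1,r_2)$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $h'\ge0$ on $J$ and $w'(r_1)=0\le w''(r_1)$, then $w'>0$ on $(r_1,r_2)$.
\item If $w'\le0$ on $J$ and $h'(r_1)=0\ge h''(r_1)$, then $h'<0$ on $(r_1,r_2)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i) we have $F(r_1)\ge0$, and $F'>0$ wherever $w'\ge0$. Thus $F$ and $A\mu w'$ are positive just to the right of $r_1$, and both increase as long as both are positive. In (ii) the function $G/r^2=2w^2/r^2+\lambda(h^2-1)$ is nonpositive at $r_1$ and has negative derivative wherever $h'\le0$. The same argument applies to $-G/r^2$ and $-r^2A\mu h'$.
\end{proof}

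Let $\mathcal S$ be the set of zeros of $\F$ in $\mathcal O\times[0,\infty)$.

\begin{lem}[Open property]\label{lem open}
The monotone monopoles form an open subset of $\mathcal S$.
\end{lem}
\begin{proof}
Given a monotone monopole, we can choose a small $\rho>0$ and a neighborhood in $\mathcal S$ whose elements satisfy \eqref{nodal} on $[\rho,1/\rho]$, together with
\[
w>0,\ G>0\quad\text{on }(0,\rho],\qquad h>0,\ F>0\quad\text{on }[1/\rho,\infty).
\]
Take any such element. By \eqref{squares}, $hh'>0$ on $(0,\rho]$, so $h,h'>0$ there. By \eqref{tail sign}, $w>0>w'$ on $[1/\rho,\infty)$.

At a critical point in $(0,\rho)$ with $w\ge1$ we would have $w''>0$. Hence $w<1$ on $(0,\rho]$, and $w'$ is negative at points arbitrarily close to $0$. If $w'$ vanished in $(0,\rho)$, it would therefore have a zero there with $w''\ge0$. Lemma \ref{lem turn}(i) would give $w'(\rho)>0$, which is false.

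Finally, suppose that $h'$ has a first zero $r_1>1/\rho$. Then $G(r_1)\le0$, and so $h(r_1)<1$. By Lemma \ref{lem turn}(ii), $h$ decreases on $(r_1,\infty)$, contradicting $h\to1$. Thus $w'<0<h'$ everywhere, and \eqref{nodal} follows from the boundary conditions.
\end{proof}

\begin{lem}[Closed property]\label{lem closed}
A monopole with $w'\le0\le h'$ is monotone. In particular, the monotone monopoles form a closed subset of $\mathcal S$.
\end{lem}
\begin{proof}
The functions $w$ and $h$ are nonnegative and have no double zeros, so they are positive. At a zero of $w'$ we would have $w''=0$, and Lemma \ref{lem turn}(i) would contradict $w'\le0$. Zeros of $h'$ are excluded in the same way by Lemma \ref{lem turn}(ii).
\end{proof}

\subsection{Global continuation}\label{subsec global}
We quote the abstract result in the form that we need.

\begin{theorem}[{\cite[Theorem 6.1]{CWW}}]\label{thm CWW}
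Let $\mathcal U\subset\X$ be open with $U_0\in\partial\mathcal U$. Let $\F\colon\mathcal U\times(0,\infty)\to\Y$ be real analytic, with $\F_U$ Fredholm of index $0$ at every zero. Let $\cm_\loc=\{(U(\eps),\eps):0<\eps<\eps_0\}$ be a continuous curve of zeros along which $\F_U$ is invertible, with $U(\eps)\to U_0$ as $\eps\to0$. Then $\cm_\loc$ is contained in a continuous curve of zeros $\cm=\{(U(s),\eps(s)):0<s<\infty\}$, which has a real-analytic reparametrization near each point, and $(U(s),\eps(s))\notin\cm_\loc$ for large $s$. Moreover, one of the following holds.
\begin{enumerate}[label=\rm(A\arabic*)]
\item\label{A1} As $s\to\infty$,
\[
\mathcal N(s):=\|U(s)\|_\X+\frac1{\operatorname{dist}(U(s),\partial\mathcal U)}+\eps(s)+\frac1{\eps(s)}\to\infty .
\]
\item\label{A2} There are $s_n\to\infty$ such that $\mathcal N(s_n)$ is bounded but $U(s_n)$ has no convergent subsequence.
\end{enumerate}
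\end{theorem}

\begin{lem}[Compactness]\label{lem compact}
For each $c>0$, the monotone monopoles with $\eps\ge0$ and $\mu\ge c$ form a compact subset of $\X\times\R$.
\end{lem}
\begin{proof}
Proposition \ref{prop max} bounds $\eps$. On compact subintervals of $(0,\infty)$, \eqref{reduced} gives uniform $C^3$ bounds. Near both ends, the bounds of Lemma \ref{lem ends} are better than the weights of $\X$ by at least a factor $\omega$. So the set is precompact. It is closed by Lemma \ref{lem closed}.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}[Formation of a horizon]\label{thm global}
For every $\beta\ge0$, the local curve $\cm_\loc$ is contained in a continuous curve of monopoles $\cm=\{(U(s),\eps(s)):0<s<\infty\}$, locally real analytic after reparametrization, with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Monotonicity)} Every solution on $\cm$ satisfies \eqref{nodal}.
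\item \textup{(No blowup)} The coupling, the mass, and the components of the curvature tensor of $g$ in a static orthonormal frame are uniformly bounded along $\cm$.
\item \textup{(Loss of ellipticity)} $\displaystyle\lim_{s\to\infty}\,\min_{r>0}\mu(r;s)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
A solution with $\eps>0$ has $\mu\not\equiv1$, so it differs from $U_0$. By Lemma \ref{lem index} and Theorem \ref{thm local}, we may therefore apply Theorem \ref{thm CWW} with $\mathcal U=\mathcal O\setminus\{U_0\}$. The set $\cm\cup\{(U_0,0)\}$ is connected, so (a) follows from Proposition \ref{prop flat} and Lemmas \ref{lem open} and \ref{lem closed}.

The coupling and the mass were bounded in Proposition \ref{prop max} and Lemma \ref{lem ends}. Up to sign, the nonzero curvature components are
\[
\frac{1-N^2}{r^2},\qquad\frac{\dot N}{r^2},\qquad\frac{N\dot\nu}{r^2},\qquad\frac{\ddot\nu+\dot\nu^2-N\dot\nu}{r^2}.
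\]
For $r\ge1/R$ the numerators are bounded by \eqref{Komar}, \eqref{geometry} and Lemma \ref{lem pointwise}. For $r\le1/R$ they are $O(r^2)$ by \eqref{near zero}, \eqref{Komar} and the identity $2N\dot\nu=1-N^2+2\eps(K-P)$. This proves (b).

Write $\mu_{\min}=\min_r\mu$. Replacing $\mu-1$ by $(\mu-1)/(1-\mu_{\min})$ produces a point of $\partial\mathcal U$ within distance $\|U\|_\X\,\mu_{\min}/(1-\mu_{\min})$ of $U$. Thus $\mu_{\min}$ stays away from zero when $\mathcal N$ is bounded, and Lemma \ref{lem compact} excludes \ref{A2}. So \ref{A1} holds.

Suppose that (c) fails. By Lemma \ref{lem compact}, along some sequence $s_n\to\infty$ the solutions converge to a monotone monopole $(U,\eps)$. If $\eps>0$, then $U\in\mathcal U$ and $\mathcal N(s_n)$ is bounded, contradicting \ref{A1}. If $\eps=0$, then $U=U_0$ by Proposition \ref{prop flat}. Theorem \ref{thm local} then places $(U(s_n),\eps(s_n))$ on $\cm_\loc$ for large $n$, contradicting Theorem \ref{thm CWW}.
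\end{proof}

\section{Convergence to extremal black holes}\label{sec limit}

In this section we consider any sequence of monotone monopoles $(w_n,h_n,\mu_n,A_n)$, with $\beta$ fixed and $A_n(\infty)=1$, such that
\begin{equation}\label{degenerating}
\min\mu_n\to0,\qquad \alpha_n\to\alpha_c .
\end{equation}
By \eqref{geometry} and \eqref{P bound}, $\alpha_c>0$. In all limiting equations, $\eps=\alpha_c^2$.

\subsection{Throats}\label{subsec throats}
We call $(r_0,w_0,h_0)$ a \emph{throat} of the sequence if, along a subsequence, there are radii $r_n$ with
\[
\mu_n(r_n)\to0,\qquad (r_n,w_n(r_n),h_n(r_n))\to(r_0,w_0,h_0).
\]
By Lemma \ref{lem ends} and a diagonal argument, the throats form a nonempty compact subset of $[1/R,R]\times[0,1]^2$. The two types below, and the thresholds $\frac34$ and $\frac12+\frac1\beta$, appear in the local analysis of \cite{LNW,BFM2}. Here we need to know that every degenerating sequence produces one of them.

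\begin{lem}[Classification of throats]\label{lem throats}
Every throat is of one of the following types.
\begin{enumerate}[label=\rm(T\arabic*)]
\item\label{T1} \textup{(Coulomb type)} $w_0=0$, $r_0=\alpha_c$ and $\alpha_c^2h_0^2\ge\frac34$. If $\beta>0$, then $h_0=1$.
\item\label{T2} \textup{(Core type)} $\beta>0$, $0<w_0\le h_0<1$, $F=G=0$ at $(r_0,w_0,h_0)$, and $\alpha_c^2(w_0^2+h_0^2)=1$. If $\beta\le2$, then $r_0\ge\alpha_c$. If $\beta>2$, then $r_0<\alpha_c$ and $\alpha_c^2\ge\frac12+\frac1\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
Translate $\tau$ so that $r_n$ corresponds to $\tau=0$. By \eqref{geometry} and \eqref{universal}, a subsequence converges locally uniformly, with derivatives, to a solution of \eqref{tau system}--\eqref{constraint} on $\R$ with $N\ge0=N(0)$. Since $\dot N\le2N$, we have $N=0$ for $\tau\ge0$, and then $K=0$ there as well. Solutions of \eqref{tau system} are analytic in $\tau$, so $N\equiv0$ and $(r,w,h)\equiv(r_0,w_0,h_0)$ on $\R$. The equations reduce to
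\[
w_0F=h_0G=0,\qquad 2\eps P=1,\qquad \dot\kappa=2\eps(P_1-P_3)-\kappa^2 .
\]
As $\kappa$ is defined on all of $\R$, we must have $P_1\ge P_3$ and $\kappa^2\le2\eps(P_1-P_3)\le1$.

Suppose that $w_0=0$. The functions $z_n=-\dot w_n/w_n>0$ solve \eqref{Riccati} on $\R$ with locally bounded coefficients. They are therefore locally uniformly bounded, since a large value would cause blowup within unit time. A limit $z\ge0$ satisfies
\[
\dot z=z^2-\kappa z+1-r_0^2h_0^2\ge(z-\tfrac12)^2+\tfrac34-r_0^2h_0^2\qquad\text{on }\R,
\]
which is possible only if $r_0^2h_0^2\ge\frac34$. In particular $G=0$, that is, $\lambda(1-h_0^2)=0$. Then $P=1/(2r_0^2)$, so $r_0=\alpha_c$. This is \ref{T1}.

Suppose that $w_0>0$, so that $F=0$. If $h_0=0$, then $w_0=1$ and $P_1=0<P=P_3$, which is impossible. Hence $h_0>0$ and $G=0$, and this forces $\beta>0$ and $h_0<1$. From $F=G=0$ we get
\[
2P_1=h_0^2(1-w_0^2),\qquad 2P_3=w_0^2(1-h_0^2),\qquad \beta^2(1-w_0^2)(1-h_0^2)=4w_0^2h_0^2 .
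\]
So $P_1\ge P_3$ means $w_0\le h_0$, and $S:=w_0^2+h_0^2=2P=\alpha_c^{-2}$. Furthermore,
\[
1-S=\Big(\frac4{\beta^2}-1\Big)w_0^2h_0^2,\qquad r_0^2-\alpha_c^2=\frac{w_0^2(1-S)}{h_0^2S},
\]
which gives the comparison between $r_0$ and $\alpha_c$. For $\beta>2$, inserting $w_0^2h_0^2\le S^2/4$ into the first identity yields $(\alpha_c^2-\frac12)^2\ge\beta^{-2}$. Since $S<2$, we conclude that $\alpha_c^2\ge\frac12+\frac1\beta$.
\end{proof}

Let $r_+$ be the largest throat radius, and pass to a subsequence along which it is attained. Let $r_-\le r_+$ be the smallest throat radius of that subsequence, and pass to a further subsequence along which it too is attained. On each compact subset of $(0,r_-)\cup(r_+,\infty)$ the functions $\mu_n$ are bounded away from zero. By \eqref{reduced}, we may thus assume that $(w_n,h_n,\mu_n)$ converges there, with all derivatives, to a solution $(w,h,\mu)$. By \eqref{mass tail}, the masses converge, and $A_n$ converges on $(r_+,\infty)$ to a positive function $A$.

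\subsection{Monotone fronts}\label{subsec fronts}
\begin{definition}\label{def front}
A \emph{monotone front} is a solution of \eqref{EYMH} on an interval $(r_+,\infty)$, $r_+>0$, such that $(w,h,\mu,A)\to(0,1,1,1)$ at infinity, $\mu k$ and $\kappa$ are bounded, and
\[
w'\le0\le h',\qquad 0<\mu\le4\log^2(r/r_+).
\]
We write $w_+$ and $h_+$ for the limits of $w$ and $h$ as $r\searrow r_+$.
\end{definition}

For a monotone front, $\tau\to-\infty$ as $r\searrow r_+$, so the sphere $r=r_+$ lies at infinite proper distance. Since $A\le1$, the lapse $AN$ and its derivative $AN\dot\nu/r$ with respect to proper distance both tend to zero there. In this sense $r=r_+$ is a horizon with zero surface gravity, and the front is the exterior of an extremal black hole.

\begin{lem}\label{lem exterior}
The limit $(w,h,\mu,A)$ on $(r_+,\infty)$ is a monotone front, and $(r_+,w_+,h_+)$ is a throat. If this throat is of type \ref{T1}, then the front is \eqref{ERN} with $\alpha=\alpha_c$. If it is of type \ref{T2}, then $0<w<1$ and $0<h<1$ on $(r_+,\infty)$.
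\end{lem}
\begin{proof}
Choose $r_n\to r_+$ with $N_n(r_n)\to0$. The inequality $\dot N\le2N$ says that $N'\le2/r$. Thus $N_n(r)\le N_n(r_n)+2\log(r/r_n)$ for $r>r_n$, which gives the bound for $\mu$. The other conditions follow from \eqref{geometry} and Lemmas \ref{lem pointwise} and \ref{lem ends}. Since $\mu\to0$ as $r\searrow r_+$, a diagonal argument shows that $(r_+,w_+,h_+)$ is a throat.

In case \ref{T1}, monotonicity gives $w\equiv0$, and also $h\equiv1$ if $\beta>0$. If $\beta=0$, then $r^2A\mu h'$ is constant. It tends to zero at $r_+$ because $\mu k$ is bounded, so again $h\equiv h(\infty)=1$. Now $A\equiv1$ and $(r\mu)'=1-\alpha_c^2/r^2$, with $\mu=0$ at $r_+=\alpha_c$. This is \eqref{ERN}.

In case \ref{T2}, monotonicity gives $w<1$ and $h>0$. The function $w\ge0$ is a nontrivial solution of a linear equation, so it is positive. If $h$ reached the value $1$, it would equal $1$ from then on, and its equation would give $w=0$.
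\end{proof}

The next lemma is the counterpart of the nonexistence results for fronts in \cite{CJ}.

\begin{lem}[Nonexistence of monotone fronts of core type]\label{lem no fronts}
Let $0<\beta\le2$. There is no monotone front with $w_+,h_+>0$ and $F=G=0$ at $(r_+,w_+,h_+)$.
\end{lem}
\begin{proof}
Suppose that there is one, and set
\[
\Psi:=A\mu\Big(\frac{wh'}h-2w'\Big)\ge0 .
\]
Since $\mu k$ is bounded, $h\ge h_+>0$ and $\mu\to0$, we have $\Psi\to0$ as $r\searrow r_+$. From \eqref{EYMH},
\begin{equation}\label{defect}
\Psi'=\frac{Aw}{r^2}(G-2F)+r^2A\mu h'\Big(\frac w{r^2h}\Big)' .
\end{equation}
The last term is nonpositive by monotonicity. In the first, $w$ cancels from
\[
G-2F=2-\lambda r^2-(2-\lambda)r^2h^2 .
\]
Because $0<\lambda\le2$ and $h'\ge0$, this function is strictly decreasing. It vanishes at $r_+$, so it is negative for $r>r_+$. As $w_+>0$, we find that $\Psi'<0$ just to the right of $r_+$. Hence $\Psi<0$ there, a contradiction.
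\end{proof}

For a heavy Higgs field it is the Coulomb type that is excluded, by the following estimate.

\begin{lem}\label{lem heavy}
There are absolute constants $\beta_1>2$ and $C$ such that, if $\beta\ge\beta_1$, every monotone monopole has
\[
\alpha^2\le\tfrac12+C\beta^{-1/2}<\tfrac34 .
\]
\end{lem}
\begin{proof}
Since $\mu>0$ and $(r\mu)'\le1-2\eps w^2h^2$, we have $2\eps\int_0^\rho w^2h^2\,dr<\rho$ for all $\rho>0$. By \eqref{universal}, for $r\le1$,
\[
w^2h^2\ge1-(1-w^2)-(1-h^2)\ge1-Cr-\min\{1,C(\beta r)^{-2}\}.
\]
So the integral is at least $\rho-C\rho^2-C/\beta$ for $\rho\le1$. Now take $\rho=\beta^{-1/2}$.
\end{proof}

\subsection{Limiting solutions}\label{subsec limiting}
We now describe the end of the global curve.

\begin{theorem}[Extremal limit]\label{thm limit}
Let $\beta\ge0$ and let $\cm$ be the curve of Theorem \ref{thm global}. Every sequence $s_n\to\infty$ has a subsequence for which $\alpha(s_n)\to\alpha_c\in(0,\infty)$ and the following hold for some $0<r_-\le r_+<\infty$.
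\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Extremal exterior)} On $(r_+,\infty)$ the solutions converge in $C^\infty_\loc$ to the exterior of an extremal black hole, that is, to a monotone front in the sense of Definition \ref{def front}. The masses converge to its mass.
\item \textup{(Regular interior)} On $(0,r_-)$ the functions $(w,h,\mu)$ converge in $C^\infty_\loc$ to a solution of \eqref{reduced} with a regular center. It satisfies $\mu\to0$ as $r\nearrow r_-$, and $r_-$ lies at infinite proper distance from the center.
\item \textup{(Light Higgs field)} If $0\le\beta\le2$, then $r_-=r_+=\alpha_c\ge\sqrt3/2$, and the exterior is the extremal Reissner--Nordstr\"om solution \eqref{ERN}. In particular, along the whole curve,
\[
\lim_{s\to\infty}M(s)/\alpha(s)=1 .
\]
\item \textup{(Heavy Higgs field)} If $\beta\ge\beta_1$, then the exterior has non-Abelian hair: $0<w<1$ and $0<h<1$ on $[r_+,\infty)$. Moreover $r_+<\alpha_c$ and, with an absolute constant $C$,
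\[
\tfrac12+\beta^{-1}\le\alpha_c^2\le\tfrac12+C\beta^{-1/2},\qquad r_+\le C\beta^{-1/4}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm global}, a subsequence satisfies \eqref{degenerating}. Define $r_\pm$ and extract limits as at the end of Section \ref{subsec throats}. Part (a) follows from Lemma \ref{lem exterior} and \eqref{mass tail}.

For (b), regularity of the center follows from Lemmas \ref{lem ends} and \ref{lem center}. Let $\tau=0$ correspond to $r=1/(2R)$. As in Lemma \ref{lem throats}, we obtain a limit solving \eqref{tau system} on $\R$, now with $N(0)\ge\frac18$. The first paragraph of that proof shows that a zero of $N$ would force $N\equiv0$. Hence $N>0$ on $\R$. Consequently, if $r_n\to r_-$ and $\mu_n(r_n)\to0$, the corresponding values of $\tau$ tend to $+\infty$, and so $r(\tau)\le r_-$ for all $\tau$. Thus $\int_0^\infty N\,d\tau<\infty$. Since $\dot N$ is bounded, $N\to0$ as $\tau\to\infty$. By a diagonal argument $\lim_{\tau\to\infty}r(\tau)$ is a throat radius, so it equals $r_-$. Finally, $\int_0^\infty r\,d\tau=\infty$.

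Let $\beta\le2$. By Lemmas \ref{lem throats} and \ref{lem no fronts}, the throat $(r_+,w_+,h_+)$ is of type \ref{T1}. Lemma \ref{lem exterior} then identifies the exterior, and $r_+=\alpha_c\ge\sqrt3/2$. Every throat has radius at least $\alpha_c$ by Lemma \ref{lem throats}, so $r_-=r_+$. We have also shown that each sequence $s_n\to\infty$ has a subsequence with $M/\alpha\to1$. This proves (c).

Let $\beta\ge\beta_1$. Lemma \ref{lem heavy} gives the upper bound for $\alpha_c^2$ and excludes \ref{T1}. Lemmas \ref{lem throats} and \ref{lem exterior} give everything else in (d) except the last bound. For that, note that $h_+^2\ge1/(2\alpha_c^2)\ge\frac23$ and
\[
r_+^2h_+^2=1-w_+^2\le2-\alpha_c^{-2}\le C\beta^{-1/2}.\qedhere
\]
\end{proof}

\begin{remark}
For $2<\beta<\beta_1$, Lemma \ref{lem exterior} shows that each limiting exterior is either \eqref{ERN} or has hair, but we do not decide which. The computations in \cite{LW} put the change near $\beta=12.6$. We also do not prove that $\alpha_c$ is independent of the subsequence, or that the solutions in (d) extend smoothly across their horizons. According to \cite{BFM2,LW}, non-integer powers of $r-r_+$ should be expected there.
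\end{remark}

\appendix

\section{Proofs from Section \ref{subsec flat}}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem center}]
The hypothesis gives $P=O(r^{2\delta})$. So the first two equations of \eqref{reduced} take the form
\begin{align*}
D^2h+Dh-2h&=O(r^\delta)h+O(r^\delta)Dh,\\
D^2u-Du-2u&=O(r^\delta)u+O(r^\delta)Du+O(r^2h^2).
\end{align*}
The operators on the left annihilate $r,r^{-2}$ and $r^2,r^{-1}$ respectively, and the negative powers are excluded by boundedness. We may decrease $\delta$ to make it irrational, so that no logarithms arise. Each use of the variation of constants formula then gains a factor $r^\delta$, until the exponents $1$ and $2$ are reached. After finitely many steps we obtain the bounds for $h$ and $u$ in \eqref{near zero} and the limits in \eqref{center}. Now $k+P=O(r^2)$, and the bounds for $\mu$ follow from $r(1-\mu)=2\eps\int_0^r(\mu k+P)$.

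By Levinson's theorem \cite[Chapter 3, \S8]{CL}, the linear equation for $h$ has a basis of solutions asymptotic to $r$ and $r^{-2}$. So $a=0$ implies $h\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop flat}]
The flat system is \eqref{scaled} with $t=1$. For nonnegative $w,h$ it is cooperative in $(-w,h)$. The Prasad--Sommerfield pair and the pair
\[
(\overline w,\underline h)=\Big(\frac r{\sinh r},\ \coth r-\frac1r\Big),\qquad(\underline w,\overline h)=\big(e^{-r},\ \min\{1,(Lr)^{1/2}\}\big)
\]
are respectively a subsolution and a weak supersolution in this order. Here $L\ge1$ is chosen so that $2e^{-2r}-\frac34\ge\lambda r^2$ for $r\le1/L$. Since $\underline w\le\overline w$ and $\underline h\le\overline h$, monotone iteration on $[1/n,n]$ and a passage to the limit give a solution with $\underline w\le w\le\overline w$ and $\underline h\le h\le\overline h$. At a point where $h=1$ we would have $h'=0<h''$, so $h<1$. Near the origin $D^2u-Du-2u=O(r^2)$, whence $u,Du=O(r^{3/2})$, and also $h,Dh=O(r^{1/2})$. By Lemma \ref{lem center}, the solution is a monopole.

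For uniqueness we use a sweeping argument. Let $(w_1,h_1)$ and $(w_2,h_2)$ be flat monopoles with values in $(0,1)^2$. For $t>1$ put $W=w_1(tr)$ and $H=th_1(tr)$, which solve \eqref{scaled}. We claim that
\begin{equation}\label{sweep}
H\ge h_2\text{ on }(0,\infty)\quad\Longrightarrow\quad W\le w_2\ \text{ and }\ H\ge th_2\text{ on }(0,\infty).
\end{equation}
Indeed, on a component of $\{W>w_2\}$,
\[
(W'w_2-Ww_2')'=Ww_2\Big(\frac{W^2-w_2^2}{r^2}+H^2-h_2^2\Big)>0 .
\]
This Wronskian vanishes at $0$ and $\infty$. So it is nonnegative at the left end of the component and nonpositive at the right end, a contradiction. Hence $W\le w_2$. Next, $q=H/h_2$ tends to $t$ at infinity, and on a component of $\{q<t\}$,
\[
(r^2h_2^2q')'=Hh_2\big(2(W^2-w_2^2)+\lambda r^2(H^2-h_2^2+1-t^2)\big)\le0 .
\]
At the left end $r^2h_2^2q'\le0$, so $q$ is nonincreasing on the component and cannot tend to $t$ at its right end. This proves \eqref{sweep}.

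Let $\mathcal T$ be the set of $t>1$ for which $H\ge h_2$. It is closed in $(1,\infty)$. It contains all large $t$, because $h_1$ and $h_2$ are comparable to $\min\{r,1\}$. It is open by \eqref{sweep}, since $h_1(t'r)/h_1(tr)\to1$ uniformly in $r$ as $t'\to t$. Therefore $\mathcal T=(1,\infty)$, and
\[
w_1(tr)\le w_2(r),\qquad h_1(tr)\ge h_2(r)\qquad\text{for all }t>1,\ r>0 .
\]
Letting $t\to1$ and exchanging the two solutions gives uniqueness. The same inequalities then show that $w'\le0\le h'$, and Lemma \ref{lem closed} gives \eqref{nodal}.
\end{proof}

\end{document}
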